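\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral Gaps for Sharp Openings]{Spectral Gaps for Quantum Baker's Maps with Sharp Openings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Balazs--Voros quantum baker's map, opened by a sharp projector, has a spectral gap which is uniform in the semiclassical limit, whatever the size and position of the opening. This was previously known for maps whose discontinuities are removed by smooth cutoffs. We also prove the fractal Weyl upper bound for sharp openings, including the bound $\mathcal O(N^\delta)$ for the matrices on which Nonnenmacher and Zworski formulated their conjecture.
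\end{abstract}

\maketitle

\section{Introduction}

Quantum baker's maps with an opening are among the standard models of chaotic scattering. They are explicit $N\times N$ contractions whose eigenvalues play the role of resonances. As $N\to\infty$, one asks whether the eigenvalues stay away from the unit circle (a spectral gap) and how many stay away from the origin (a fractal Weyl law). See the reviews by Nonnenmacher \cite{No} and Novaes \cite{Nov}. In the form in which these maps were introduced, and in which they are used in physics, both the dynamics and the opening are discontinuous, and waves are diffracted at the discontinuities. The available theorems remove this effect by inserting smooth cutoffs. In this paper, we prove a spectral gap and a fractal Weyl upper bound for the discontinuous maps themselves.

Fix an integer $M\ge2$ and a number $\theta\in[0,1)$, and write $e(t)=e^{2\pi it}$. On $\ell^2_n=\ell^2(\{0,\dots,n-1\})$, consider the unitary Fourier transform
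\[
\F_nu(m)=\frac1{\sqrt n}\sum_{j=0}^{n-1}e\Big(-\frac{(m+\theta)(j+\theta)}n\Big)u(j).
\]
For a function $f$ on $[0,1)$, let $f_n$ be the operator of multiplication by $f((j+\theta)/n)$, and put $f_n^\F=\F_n^*f_n\F_n$. For $N=KM$, the closed and open quantum baker's maps are
\begin{equation}\label{eq:def}
U_N=\F_N^*\diag(\F_K,\dots,\F_K),\qquad B_N=\tau_N^\F\,U_N\,\sigma_N .
\end{equation}
The choice $\theta=0$ is that of Balazs--Voros \cite{BV}, and $\theta=1/2$ is that of Saraceno \cite{Sa}. We assume only that
\begin{equation}\label{eq:hyp}
\begin{gathered}
\sigma,\tau:[0,1)\to[0,1]\ \text{ have bounded variation},\\
\sup\nolimits_O\sigma<1\ \text{ for some nonempty open interval }O\subset(0,1).
\end{gathered}
\end{equation}
A \emph{sharp opening} is the case where $\tau\equiv1$ and $\sigma$ is the indicator function of a finite union of intervals. For example, removing the middle third gives the matrix
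\begin{equation}\label{eq:example}
B_N=\F_N^*\begin{pmatrix}\F_{N/3}&0&0\\0&0&0\\0&0&\F_{N/3}\end{pmatrix}
\end{equation}
studied by Nonnenmacher--Zworski \cite{NZ05,NZ07}, following Saraceno--Vallejos \cite{SVa}. Assumption \eqref{eq:hyp} also allows partially absorbing openings, as well as the smoothly cut off maps of Dyatlov--Jin \cite{DJ17}.

The operator $U_N$ quantizes the map
\[
(x,\xi)\mapsto\Big(\Phi(x),\frac{\xi+\lfloor Mx\rfloor}M\Big),\qquad \Phi(x)=Mx\bmod1 .
\]
With smooth cutoffs, the entries of $B_N$ decay rapidly away from the graph of $\Phi$. For a sharp opening they decay only like the inverse of the distance, and Egorov's theorem fails in operator norm. Moreover, the trapped set of \eqref{eq:example} contains the corner $(0,0)$, a fixed point lying on the discontinuities, where the semiclassical approximation is known to be anomalous (see Saraceno--Voros \cite{SVo}). A wave near the corner can be diffracted at every step. Our main result is that diffraction never closes the gap:

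\begin{theorem}\label{thm:gap}
Assume \eqref{eq:hyp} and let $\kappa>0$. There exists $\beta>0$ such that for all sufficiently large $N=KM$,
\[
\Spec(B_N)\subset\{|\lambda|<M^{-\beta}\},\qquad
\|(B_N-\lambda)^{-1}\|\le N^\kappa\quad\text{for }|\lambda|\ge M^{-\beta}.
\]
Consequently, $\|B_N^t\|\le N^\kappa M^{-\beta t}$ for all integers $t\ge0$.
\end{theorem}

As in Dyatlov--Zahl \cite{DZ} and \cite{DJ17}, the proof in \S\ref{sec:proof1} localizes a slowly decaying state in position and in frequency, and then applies the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}. The difficulty lies in the localization, for which we use two new ingredients. The first is an escape function of uniformly bounded mean oscillation. Its small exponentials are Muckenhoupt weights, so sharp cutoffs remain bounded on the weighted spaces. The second is an Egorov theorem for such functions, valid on quasimodes of $U_N$. It rests on the fact that the operator describing diffraction at the corner has no eigenvalues. The argument is by contradiction and does not give a value of $\beta$.

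We next consider the counting function, with multiplicities,
\[
\mathcal N_N(\nu)=\big|\Spec(B_N)\cap\{|\lambda|\ge M^{-\nu}\}\big|.
\]
Identify $[0,1)$ with $\T=\R/\Z$, and let $W\ne\emptyset,\T$ be a finite union of closed arcs. Let $\delta$ be the upper box dimension of the survivor set
\[
\Gamma=\{x\in\T:\ \Phi^t(x)\in W\text{ for all }t\ge0\},
\]
with $\delta=0$ if $\Gamma$ is empty. The endpoints of $W$ are arbitrary and may belong to $\Gamma$.

\begin{theorem}\label{thm:weyl}
Assume that $\tau\equiv1$ and that $\sigma$ vanishes outside $W$. Then for all $\nu,\epsilon>0$,
\[
\mathcal N_N(\nu)=\mathcal O(N^{\delta+\epsilon})\qquad\text{as }N=KM\to\infty .
\]
If $W=\bigcup_{b\in\mathcal A}[\frac bM,\frac{b+1}M]$ with $\mathcal A\subset\{0,\dots,M-1\}$ and $1<|\mathcal A|<M$, then
\[
\mathcal N_N(\nu)=\mathcal O(N^\delta),\qquad\delta=\frac{\log|\mathcal A|}{\log M}.
\]
\end{theorem}

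The second estimate is the upper bound in the fractal Weyl law conjectured for \eqref{eq:example} in \cite{NZ05,NZ07}. We do not address the lower bound. The proof in \S\ref{sec:proof2} combines an approximate inverse identity of Li \cite{Li} with an expansion of the diffracted waves into operators of rank one.

For smooth systems with hyperbolic trapped sets, fractal Weyl upper bounds go back to Sj\"ostrand \cite{Sj90}, and they were proved for smooth open quantum maps by Nonnenmacher--Sj\"ostrand--Zworski \cite{NSZ}. Spectral gaps were obtained under a pressure condition by Nonnenmacher--Zworski \cite{NZ09}. That condition was removed in \cite{BD} for hyperbolic surfaces and by Vacossin \cite{Va} for smooth open maps in two dimensions. For baker's maps with smooth cutoffs, Dyatlov--Jin \cite{DJ17}, \cite[\S5]{DJ18a} proved a gap of size $\beta>\max(0,\frac12-\delta)$. They also proved in \cite{DJ17} the bound $\mathcal O(N^{\delta+\epsilon})$, from which Li \cite{Li} removed the $\epsilon$. Recent refinements and extensions are due to Cunningham \cite{Cu}, Jin--Zhang--Zhang \cite{JZZ}, and Li--Zhang \cite{LZ}.

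For sharp openings, exact results are available for the Walsh quantization, which has no diffraction; see \cite{NZ07} and Keating et al.\ \cite{KNNS}. That model does not always have a gap. The maps \eqref{eq:def} with sharp openings have been studied numerically in \cite{NZ05}, by Pedrosa et al.\ \cite{PCWE}, and recently by Ermann \cite{Er}, who finds eigenvalues attributed to diffraction and points out that the bounds of \cite{DJ17,Li} do not apply. The computations in \cite[\S1.3]{DJ17} also show that removing the cutoff changes the spectrum. To our knowledge, both theorems above are new even for \eqref{eq:example}.

\section{The quantum baker's map}

In this section, we fix notation and compute the error in Egorov's theorem exactly. We then show that $B_N$ remains bounded after conjugation by small exponentials of functions of bounded mean oscillation.

\subsection{Preliminaries}
We write $U=U_N$, $x_j=(j+\theta)/N$ and $\hat v=\F_Nv$. The distance on $\T$ is denoted by $d$, and constants $C$ do not depend on $N$. For $0\le b<M$, define $\Pi_b:\ell^2_N\to\ell^2_K$ by $\Pi_bu(l)=u(bK+l)$. Then
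\begin{equation}\label{eq:blocks}
U=\F_N^*\sum_{b=0}^{M-1}\Pi_b^*\F_K\Pi_b,\qquad \Pi_b(f\circ\Phi)_N=f_K\Pi_b .
\end{equation}
With $x=x_j$ and $y=\Phi(x_{bK+l})=(l+\theta)/K$, the entries of $U$ are
\begin{equation}\label{eq:kernel}
\begin{gathered}
U(j,bK+l)=\frac{\sqrt M}N\,e(bKx)\,\mathcal D_K(x-y),\\
\mathcal D_n(t)=\sum_{m=0}^{n-1}e((m+\theta)t)=\frac{e((n+\theta)t)-e(\theta t)}{e(t)-1}.
\end{gathered}
\end{equation}
The matrices $\F_n$ are symmetric. Hence the time reversal $\J u=\overline{\F_Nu}$ is an antiunitary involution, and for real $f$,
\begin{equation}\label{eq:reversal}
\J U\J=U^*,\qquad \J f_N\J=f_N^\F .
\end{equation}

For $g\in L^1(\T)$, let $c_k(g)=\int_0^1g(x)e(-kx)\,dx$. Let $\|g\|_\BMO$ be the supremum over all arcs $I$ of $|I|^{-1}\int_I|g-\langle g\rangle_I|$, where $\langle g\rangle_I$ is the mean of $g$ on $I$. We use two classical facts; see \cite[Chapter VI]{Ga}. The first is Fefferman's inequality: if $p$ is a trigonometric polynomial with only negative frequencies, then
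\begin{equation}\label{eq:fefferman}
\Big|\int_0^1gp\,dx\Big|\le C\|g\|_\BMO\|p\|_{L^1}.
\end{equation}
The second concerns the projection $P$ of $L^2(\T)$ onto the nonnegative frequencies. There are absolute constants $c_*,C>0$ such that for real $g$ and $z\in\C$,
\begin{equation}\label{eq:hmw}
\|e^{zg}Pe^{-zg}\|_{L^2\to L^2}\le C\qquad\text{if }|z|\,\|g\|_\BMO\le c_* .
\end{equation}
Indeed, the John--Nirenberg inequality bounds the $A_2$ constant of $|e^{zg}|^2$, and the theorem of Hunt--Muckenhoupt--Wheeden \cite{HMW} applies.

\subsection{One-step propagation}
For real $g$, the error in Egorov's theorem is the self-adjoint operator
\[
\Delta(g)=g_N-U(g\circ\Phi)_NU^* .
\]
By \eqref{eq:reversal}, its counterpart in frequency is
\begin{equation}\label{eq:dual}
\J\Delta(g)\J=g_N^\F-U^*(g\circ\Phi)^\F_NU .
\end{equation}
Given an integer $D\le K/2$ and $v\in\ell^2_N$, we record the lowest and the highest $D$ frequencies of each block in the functions
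\begin{equation}\label{eq:edges}
\begin{aligned}
v_b^+(x)&=\sum_{0\le m<D}\hat v(bK+m)\,e((m+\theta)x),\\
v_b^-(x)&=\sum_{-D\le m<0}\hat v((b+1)K+m)\,e((m+\theta)x).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:hankel}
Let $g$ be a real trigonometric polynomial of degree at most $D\le K/2$, and put $h(b,b')=\int_0^1g\,v_b^-\,\overline{v_{b'}^+}\,dx$. Then
\begin{equation}\label{eq:hankel}
\langle\Delta(g)v,v\rangle=2\Re\Big[\sum_{b=0}^{M-2}h(b,b+1)+e(\theta)h(M-1,0)-e(\theta)\sum_{b=0}^{M-1}h(b,b)\Big].
\end{equation}
Moreover,
\begin{gather}
|h(b,b')|\le C\|g\|_\BMO\,\|v_b^-v_{b'}^+\|_{L^1(0,1)},\label{eq:hbound}\\
\|\Delta(g)\|\le C\|g\|_\BMO,\qquad\|\Delta(g)\|^2\le C\sum_{k\ge1}k|c_k(g)|^2.\label{eq:dbound}
\end{gather}
\end{lemma}

\begin{proof}
Write $c_k=c_k(g)$. For $n\in\{K,N\}$, the $(m,m')$ entry of $\F_ng_n\F_n^*$ is
\[
c_{m-m'}+e(\theta)c_{m-m'+n}+e(-\theta)c_{m-m'-n}.
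\]
By \eqref{eq:blocks}, $\F_N\Delta(g)\F_N^*$ is $\F_Ng_N\F_N^*$ minus the block diagonal matrix with blocks $\F_Kg_K\F_K^*$. The terms $c_{m-m'}$ cancel inside each block and survive between adjacent blocks. Since
\[
h(b,b')=\sum_{m,m'=0}^{D-1}c_{m+m'+1}\,\hat v((b+1)K-1-m')\,\overline{\hat v(b'K+m)},
\]
they give the first sum in \eqref{eq:hankel}. The terms containing $e(\pm\theta)$, for $n=N$ and $n=K$, give the other two contributions.

The polynomial $v_b^-\overline{v_{b'}^+}$ has only negative frequencies, so \eqref{eq:fefferman} gives \eqref{eq:hbound} and hence the first bound in \eqref{eq:dbound}. The second follows by taking the Hilbert--Schmidt norm of the matrix $(c_{m+m'+1})$.
\end{proof}

The error is thus produced by interference across the frequency cuts. Away from the discontinuities we recover an Egorov theorem of the type proved by Degli Esposti--Nonnenmacher--Winn \cite{DNW}. For $f\in C_c((0,1))$, extended by zero to $\R$, put $f^b(x)=f(Mx-b)$.

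\begin{lemma}\label{lem:interior}
For real $f,g\in C_c((0,1))$ and $0\le b<M$, we have as $N\to\infty$
\[
\big\|(g^b)_N^\F\,f_N\,U-U\,g_N^\F\,(f^b)_N\big\|\to0 .
\]
\end{lemma}

\begin{proof}
If $p$ is a fixed real trigonometric polynomial, then by \eqref{eq:hankel} the quadratic form of $\Delta(p)$ involves only frequencies at bounded distance from $K\Z$. Thus $(g^b)^\F_N\Delta(p)=0$ for large $N$. Approximating $f$ uniformly gives $\|(g^b)^\F_N\Delta(f)\|\to0$. Exchanging $f$ and $g$, conjugating by $\J$ and taking adjoints gives $\|\J\Delta(g)\J\,(f^b)_N\|\to0$. Up to $o(1)$, the two operators in the statement are therefore
\[
(g^b)_N^\F\,U\,(f\circ\Phi)_N\qquad\text{and}\qquad(g\circ\Phi)_N^\F\,U\,(f^b)_N .
\]
By \eqref{eq:blocks}, both equal $\F_N^*\Pi_b^*g_K\F_Kf_K\Pi_b$.
\end{proof}

\subsection{Weighted estimates}
Fix $C_0>0$ and $\rho\in(0,1)$. We consider functions $G:\T\to\R$, depending on $N$, such that
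\begin{equation}\label{eq:admissible}
|G|\le C_0\log N,\quad\Lip G\le C_0N^\rho,\quad\|G\|_\BMO\le C_0,\quad|G\circ\Phi-G|\le C_0 .
\end{equation}
In the next proposition, the passage from weights to commutators is the device of Coifman--Rochberg--Weiss \cite{CRW}.

\begin{proposition}\label{prop:weighted}
Assume \eqref{eq:admissible}. Let $A\in\{G_N,G_N^\F\}$ and $Y\in\{U,\sigma_N,\tau_N^\F,B_N\}$. Then $\|[A,Y]\|\le C$, and uniformly in $N$ as $\gamma\to0$,
\[
e^{\gamma A}Ye^{-\gamma A}=Y+\gamma[A,Y]+\mathcal O(\gamma^2).
\]
\end{proposition}

\begin{proof}
By the Cauchy estimates, it suffices to find $s>0$ such that $\|e^{zA}Ye^{-zA}\|\le C$ for $|z|\le s$. Choose $s\le\min(1,c_*/C_0)$ with $\rho+2C_0s<1$.

\noindent
1. Put
\[
k_z(x,y)=\frac{e^{z(G(x)-G(y))}-1}{e(x-y)-1}\quad(x\ne y),\qquad k_z(x,x)=0 .
\]
Off the diagonal, $P$ has kernel $1/(1-e(x-y))$. Hence $k_z$ is the kernel of $P-e^{zG}Pe^{-zG}$, which is uniformly bounded on $L^2(\T)$ by \eqref{eq:hmw}.

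Let $L=N^{\rho+2C_0s}$. The numerator of $k_z$ vanishes on the diagonal and is $CL$-Lipschitz. The denominator is Lipschitz and has modulus at least $4d(x,y)$. Thus $|k_z|\le CL$, and moving $x$ and $y$ by at most $M/N$ changes $k_z(x,y)$ by at most
\[
CL\min\Big(1,\frac1{Nd(x,y)}\Big).
\]
Let $n\in\{K,N\}$, and replace $k_z$ on each rectangle $[\frac jN,\frac{j+1}N)\times[\frac ln,\frac{l+1}n)$ by its value at $(x_j,\frac{l+\theta}n)$. By Schur's test, this changes the operator by $\mathcal O(LN^{-1}\log N)=o(1)$. It follows that the matrices
\begin{equation}\label{eq:discrete}
\Big(\frac1Nk_z\Big(x_j,\frac{l+\theta}n\Big)\Big)_{j,l}
\end{equation}
have uniformly bounded norms.

\noindent
2. By \eqref{eq:kernel}, the entries of $e^{zG_N}Ue^{-z(G\circ\Phi)_N}-U$ are
\[
\frac{\sqrt M}N\,e(bKx)\big[e((K+\theta)(x-y))-e(\theta(x-y))\big]k_z(x,y).
\]
Each of its $M$ blocks is a combination of two copies of \eqref{eq:discrete}, multiplied on both sides by diagonal unitary matrices. Since $G\circ\Phi-G$ is bounded, we obtain $\|e^{zG_N}Ue^{-zG_N}\|\le C$. Taking adjoints gives the same bound for $U^*$.

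The projection onto the frequencies $0\le m<n$ has entries $N^{-1}\mathcal D_n(x_j-x_l)$, so the same argument applies to it, uniformly in $n\le N$. By summation by parts, $\sigma_N^\F$ and $\tau_N^\F$ are linear combinations of these projections with coefficients bounded in $\ell^1$. Hence their conjugates by $e^{zG_N}$ are bounded too. Finally, $\sigma_N$ and $\tau_N$ commute with $G_N$. This settles the case $A=G_N$, and the case $A=G_N^\F$ follows from \eqref{eq:reversal}.
\end{proof}

\section{Diffraction of quasimodes}

For our escape function, the bound \eqref{eq:dbound} is of the same order as the gain from the classical dynamics. We now show that the error tends to zero on quasimodes. The delicate term in \eqref{eq:hankel} is $h(M-1,0)$, which couples frequencies on the two sides of $\xi=0$. We first study it in a continuous model.

\subsection{The model at the corner}
The functions $e((m+\theta)x)$, $m\in\Z$, form an orthonormal basis of $L^2(0,1)$. Write $w=w^++w^-$, where $w^+$ contains the modes $m\ge0$ and $w^-$ the modes $m<0$. Define the isometry
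\[
Vw(x)=\begin{cases}\sqrt M\,w^+(Mx),&0\le x<1/M,\\
\sqrt M\,w^-(Mx-M+1),&1-1/M\le x<1,\\
0,&\text{otherwise}.\end{cases}
\]
It describes the action of $U^*$ on frequencies close to $0$. An $N$-independent operator attached to this discontinuity also appears in the numerical study \cite{Er}.

\begin{lemma}\label{lem:noeig}
If $|\lambda|=1$ and $w\in L^2(0,1)$ satisfies $w=\lambda Vw$, then $w=0$.
\end{lemma}

\begin{proof}
1. The series defining $w^+$ and $w^-$ extend these functions to $\R$, with $w^\pm(x+1)=e(\theta)w^\pm(x)$. They also extend them holomorphically to the upper and lower half-planes respectively, with boundary values taken in $L^2_{\mathrm{loc}}$. By Cauchy--Schwarz,
\[
|w^\pm(z)|\le C|\Im z|^{-1/2},\qquad0<\pm\Im z\le M .
\]
Put $c=\lambda\sqrt M$. On $(0,1/M)$ the equation reads
\begin{equation}\label{eq:functional}
w^-(x)=c\,w^+(Mx)-w^+(x).
\end{equation}
The right-hand side is holomorphic in the upper half-plane. By Morera's theorem, $w^-$ therefore extends holomorphically to $\Omega=\{0<\Re z<1/M,\ |\Im z|<1\}$, where it is bounded by $C|\Im z|^{-1/2}$. Averaging this bound over discs gives
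\begin{equation}\label{eq:interiorbound}
|w^-(z)|\le C\operatorname{dist}(z,\partial\Omega)^{-1/2},\qquad z\in\Omega .
\end{equation}

\noindent
2. We claim that $w^+$ is real analytic on $(0,1)$. Iterating \eqref{eq:functional} gives, for almost every $x\in(0,1)$ and every $J\ge1$,
\[
w^+(x)=c^{-J}w^+(M^{-J}x)+H_J(x),\qquad H_J(z)=\sum_{j=1}^Jc^{-j}w^-(M^{-j}z).
\]
Fix $y$ and $r$ with $[y-4r,y+4r]\subset(0,1)$, and let $I=[y-r,y+r]$. Since $|c|=\sqrt M$, \eqref{eq:interiorbound} shows that $H_J$ is holomorphic and bounded by $CJ$ on $\{|z-y|<2r\}$. Its Taylor polynomial of degree $n$ thus approximates it on $I$ within $CJ2^{-n}$. On the other hand,
\[
\sum_{J\ge1}\|w^+-H_J\|^2_{L^2(I)}=\sum_{J\ge1}\|w^+\|^2_{L^2(M^{-J}I)}<\infty,
\]
because the intervals $M^{-J}I$ have bounded overlap. Hence for each $n$ there exists $J\le2^{n/2}$ with $\|w^+-H_J\|_{L^2(I)}\le C2^{-n/4}$.

The distance in $L^2(I)$ from $w^+$ to the polynomials of degree at most $n$ is therefore $\mathcal O(2^{-n/4})$. So the Legendre coefficients of $w^+$ on $I$ decay exponentially, and its Legendre series converges uniformly in a complex neighborhood of $I$. This proves the claim. The same argument on $(1-1/M,1)$, with $w^+$ and $w^-$ exchanged and with dilations centered at $1$, shows that $w^-$ is real analytic on $(0,1)$.

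\noindent
3. Thus $w$ extends holomorphically to a union of discs centered at the points of $(0,1)$. In the upper half of this domain, $c\,w^+(Mz)-w(z)$ is holomorphic, and its boundary values vanish on $(0,1/M)$. It therefore vanishes identically, and $w(x)=c\,w^+(Mx)$ on all of $(0,1)$. Comparing this with the equation on $(1-1/M,1)$, we find $e((M-1)\theta)w^+=w^-$ on $(0,1)$. Since $w^+$ and $w^-$ are orthogonal, both vanish.
\end{proof}

It follows that approximate eigenvectors concentrate at the endpoints, with the positive frequencies at $0$ and the negative ones at $1$.

\begin{lemma}\label{lem:corner}
Let $|\lambda|=1$, and let $w_n$ be a bounded sequence in $L^2(0,1)$ with $\|w_n-\lambda Vw_n\|_{L^2}\to0$. Then $w_n\to0$ in $L^2_{\mathrm{loc}}(0,1)$ and $\|w_n^+w_n^-\|_{L^1(0,1)}\to0$.
\end{lemma}

\begin{proof}
1. By Lemma \ref{lem:noeig}, every weak limit point of $w_n$ is zero, so $w_n\to0$ weakly. Let $\chi\in C_c^\infty((0,1/M))$. The operators
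\[
w\mapsto(\chi w^-)^+,\qquad w\mapsto(\chi w^+)^-,\qquad w\mapsto(\chi\,w^+(M\,\cdot))^-
\]
are Hilbert--Schmidt. Indeed, their matrix entries are values of the Fourier transform of $\chi$ at differences of frequencies of opposite signs. Hence they map $w_n$ to sequences tending to zero in norm.

Now $w_n$ satisfies \eqref{eq:functional} up to $o(1)$ in $L^2(0,1/M)$. Multiplying by $\chi$ and projecting onto the negative modes gives $(\chi w_n^-)^-\to0$. Since also $(\chi w_n^-)^+\to0$, we have $\chi w_n^-\to0$. Therefore
\[
w_n^+(x)-\lambda\sqrt M\,w_n^+(Mx)\to0\qquad\text{in }L^2_{\mathrm{loc}}(0,1/M).
\]

\noindent
2. Fix $s\in(0,1)$. By Step 1, for each $j\ge0$ the norms of $w_n^+$ on $(sM^{-j-1},sM^{-j})$ and on $(s/M,s)$ differ by $o(1)$. The former intervals are disjoint and $w_n^+$ is bounded, so $\|w_n^+\|_{L^2(s/M,s)}\to0$. Thus $w_n^+\to0$ in $L^2_{\mathrm{loc}}(0,1)$. The same argument at the endpoint $1$ applies to $w_n^-$, which proves the first assertion.

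Finally,
\[
\|w_n^+\|_{L^2(\frac12,1)}=\|Vw_n\|_{L^2(\frac1{2M},\frac1M)}=\|w_n\|_{L^2(\frac1{2M},\frac1M)}+o(1)\to0,
\]
and likewise $\|w_n^-\|_{L^2(0,1/2)}\to0$. The second assertion follows by Cauchy--Schwarz on each half of $(0,1)$.
\end{proof}

\subsection{Propagation for quasimodes}
A \emph{quasimode} is a sequence of unit vectors $v\in\ell^2_N$, along some sequence of $N\to\infty$, such that $\|(U-\lambda)v\|\to0$ for a fixed $\lambda$ with $|\lambda|=1$. We suppress the dependence of $v$ on $N$. By \eqref{eq:reversal}, $\J v$ is then also a quasimode. For digits $b_1,\dots,b_k\in\{0,\dots,M-1\}$, put
\[
I_{b_1\dots b_k}=\sum_{i=1}^kb_iM^{-i}+(0,M^{-k}).
\]

\begin{proposition}\label{prop:quasi}
Let $v$ be a quasimode.
\begin{enumerate}
\item If $g$ is a real trigonometric polynomial, depending on $N$, with degree $o(N)$ and $\|g\|_\BMO\le C$, then
\[
\big\langle\big(U^*g_NU-(g\circ\Phi)_N\big)v,v\big\rangle\to0 .
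\]
\item If $\|(\one_{I_{b_1\dots b_k}})_Nv\|\to0$, then $\|a_N^\F v\|\to0$ for every real $a\in C_c(I_{b_k\dots b_1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove that every subsequence has a further subsequence along which the assertions hold. We may thus assume that the probability measures $\sum_m|\hat v(m)|^2\delta_{x_m}$ converge weakly to a measure $\mu$ on $\T$.

\noindent
1. We first show that
\begin{equation}\label{eq:noatoms}
\mu(\{b/M\})=0,\qquad1\le b<M .
\end{equation}
Let
\[
\varphi^{(n)}(x)=\Big(\sum_{j=1}^n\frac1j\Big)^{-1}\sum_{j=1}^n\frac{\cos2\pi jx}j .
\]
Then $|\varphi^{(n)}|\le1$, $\varphi^{(n)}(0)=1$, and $\varphi^{(n)}\to0$ pointwise on $\T\setminus\{0\}$. By \eqref{eq:dual} and \eqref{eq:dbound}, for $\varphi=\varphi^{(n)}$, $n\ge2$, and large $N$,
\begin{equation}\label{eq:logcutoff}
\|U\varphi_N^\F-(\varphi\circ\Phi)_N^\F U\|\le C(\log n)^{-1/2}.
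\end{equation}
Since $v$ is a quasimode, this implies $|\int(\varphi-\varphi\circ\Phi)\,d\mu|\le C(\log n)^{-1/2}$. Letting $n\to\infty$ gives $\mu(\{0\})=\mu(\Phi^{-1}\{0\})$, which is \eqref{eq:noatoms}.

\noindent
2. Let $v^\flat$ be the part of $v$ with frequencies $m<D$ or $m\ge N-D$. Choose $D=o(N)$, at least the degree of $g$, with $D/N$ decaying so slowly that $\|v^\flat\|^2\to\mu(\{0\})$. For every $\varphi\in C(\T)$ with $\varphi(0)=1$, we then have
\begin{equation}\label{eq:flat}
\|\varphi_N^\F v-v^\flat\|^2\to\int_{\T\setminus\{0\}}|\varphi|^2\,d\mu .
\end{equation}
For $\varphi=\varphi^{(n)}$ the right-hand side tends to zero as $n\to\infty$. By \eqref{eq:noatoms}, the same is true for $\varphi=\varphi^{(n)}\circ\Phi$. Applying \eqref{eq:logcutoff} to $v$, and letting first $N\to\infty$ and then $n\to\infty$, we obtain
\begin{equation}\label{eq:flatquasi}
\|(U-\lambda)v^\flat\|\to0 .
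\end{equation}

\noindent
3. In the notation \eqref{eq:edges}, define $w\in L^2(0,1)$ by $w^+=v_0^+$ and $w^-=e(\theta)v_{M-1}^-$. Fourier inversion and \eqref{eq:blocks} give
\[
v^\flat(j)=N^{-1/2}w(x_j),\qquad U^*v^\flat(j)=N^{-1/2}Vw(x_j).
\]
Both $w$ and $Vw$ are smooth on each interval $[\frac jN,\frac{j+1}N)$, and their piecewise derivatives have $L^2$ norm $\mathcal O(D)$. Hence they differ by $\mathcal O(D/N)$ in $L^2$ from the step functions with the same values at the points $x_j$. So \eqref{eq:flatquasi} implies $\|w-\lambda Vw\|_{L^2}\to0$, and Lemma \ref{lem:corner} yields
\begin{equation}\label{eq:consequences}
\|v_{M-1}^-v_0^+\|_{L^1}\to0,\qquad\|a_Nv^\flat\|\to0\quad\text{for all }a\in C_c((0,1)).
\end{equation}

\noindent
4. By \eqref{eq:noatoms}, we have $\|v_b^+\|_{L^2}\to0$ for $b\ge1$ and $\|v_b^-\|_{L^2}\to0$ for $b\le M-2$. Every term of \eqref{eq:hankel} other than $h(M-1,0)$ contains one of these functions. Thus \eqref{eq:hbound} and \eqref{eq:consequences} give $\langle\Delta(g)v,v\rangle\to0$. The expression in (1) equals $\langle\Delta(g)Uv,Uv\rangle$. Since $\|\Delta(g)\|\le C$ and $Uv=\lambda v+o(1)$, part (1) follows.

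\noindent
5. We turn to (2). By Lemma \ref{lem:interior}, for real $f,\psi\in C_c((0,1))$,
\[
\|(\psi^b)_N^\F f_Nv\|=\|\psi_N^\F(f^b)_Nv\|+o(1).
\]
Write $a=(\cdots(\psi^{b_1})^{b_2}\cdots)^{b_k}$ and apply this $k$ times. The function $(\cdots(f^{b_k})^{b_{k-1}}\cdots)^{b_1}$ is supported in $I_{b_1\dots b_k}$, so
\[
\|a_N^\F f_Nv\|\to0\qquad\text{for every real }f\in C_c((0,1)).
\]
Now apply Steps 1--3 to the quasimode $\J v$, and call its limit measure $\mu'$. By \eqref{eq:reversal}, \eqref{eq:flat} with $\varphi=1-f$, and \eqref{eq:consequences},
\[
\limsup\|a_N^\F(1-f)_Nv\|^2=\limsup\|a_N(1-f)_N^\F\J v\|^2\le\sup|a|^2\int_{(0,1)}|1-f|^2\,d\mu' .
\]
The right-hand side can be made arbitrarily small by the choice of $f$.
\end{proof}

\section{Spectral gaps}

We now construct an escape function satisfying \eqref{eq:admissible} and prove an uncertainty principle for the region where it is small. Theorem \ref{thm:gap} then follows from a positive commutator argument.

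\subsection{The escape function}
Choose a word $\mathbf b$ with $I_{\mathbf b}\subset O$. Appending its reversal, we may assume that $\mathbf b$ is a palindrome. Choose $a\in C_c^\infty(I_{\mathbf b};[0,1])$ which equals $1$ on an interval $[\frac qQ,\frac{q+1}Q]$, where $Q=M^k$ and $q$ is an integer with $0<q<Q-1$. Let $\epsilon\in(0,1)$ be a small number, to be fixed in Lemma \ref{lem:fup}, and put
\[
\alpha=\frac1{2kQ},\qquad T=k\Big\lfloor(1-\epsilon)\frac{\log N}{\log Q}\Big\rfloor,\qquad\omega_t=\Big(1-\frac tT\Big)_+,\qquad S=\sum_{0\le t<T}a\circ\Phi^t .
\]
The function $S$ counts visits to the opening.

The usual escape function for averaging a damping term is $\sum_t\omega_t\,a\circ\Phi^t$; see Sj\"ostrand \cite{Sj00}. It fluctuates too much to be bounded in $\BMO$. We instead allow the sum to be stopped at any time, at a cost proportional to the remaining weight:
\begin{equation}\label{eq:escape}
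E=\min_{0\le n\le T}E^{(n)},\qquad E^{(n)}=\sum_{0\le t<n}\omega_t\,a\circ\Phi^t+\alpha\sum_{t\ge n}\omega_t .
\end{equation}
Note that $E^{(n)}=E^{(T)}$ for $n\ge T$. The effect is similar to that of the maximal function in the theorem of Coifman--Rochberg \cite{CR}.

\begin{lemma}\label{lem:escape}
The function $E$ satisfies \eqref{eq:admissible} with $\rho=1-\epsilon$ and some $C_0$. Moreover,
\begin{gather}
\frac{\alpha S^2}{2T}\le E\le S\le T,\label{eq:size}\\
E\circ\Phi-E\ge\frac\alpha T\,S\circ\Phi-a.\label{eq:growth}
\end{gather}
\end{lemma}

\begin{proof}
1. Write $a_t=a\circ\Phi^t$. We have $E\le E^{(T)}\le S$. Since $a_t\le1$ and $\alpha\le1$,
\[
E\ge\alpha\sum_t\omega_ta_t=\frac\alpha T\sum_{n=1}^T\sum_{t<n}a_t\ge\frac\alpha T\sum_{n=1}^T(S-(T-n))_+\ge\frac{\alpha S^2}{2T}.
\]
This proves \eqref{eq:size}. Also $\Lip E\le C\sum_{t<T}M^t\le CN^{1-\epsilon}$.

\noindent
2. The difference $\omega_{t-1}-\omega_t$ equals $1/T$ for $1\le t\le T$ and vanishes for $t>T$. Hence for $0\le n\le T$,
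\[
E^{(n)}\circ\Phi-E^{(n+1)}=-a+\frac1T\Big[\sum_{t=1}^na_t+\alpha(T-n)\Big].
\]
The bracket lies between $\alpha S\circ\Phi$ and $T$. Taking the minimum over $n$ gives \eqref{eq:growth}. It also gives $E\circ\Phi\le\min_{n\ge1}E^{(n)}+1\le E+2$, because $E^{(1)}\le E^{(0)}+1$. Thus $|E\circ\Phi-E|\le2$.

\noindent
3. Let
\[
R=\sup_{n\ge0}\sum_{0\le t<n}(\alpha-a_t)\ge0 .
\]
Let $Z_m(x)$ be the number of digits equal to $q$ among the first $m$ digits of $x$ in base $Q$. For $m=\lceil n/k\rceil$, we have $\sum_{t<n}(\alpha-a_t)\le\frac m{2Q}-Z_m$. Under Lebesgue measure, $Z_m$ is binomial with mean $m/Q$. By Hoeffding's inequality,
\[
\int_0^1R\,dx\le\sum_{m\ge1}\int_0^1\Big(\frac m{2Q}-Z_m\Big)_+dx\le\sum_{m\ge1}m\,e^{-m/(2Q^2)}<\infty .
\]

Now let $I$ be an arc with $M^{-j-1}<|I|\le M^{-j}$, and put $E_*=\min_{n\le j}E^{(n)}$. Since $\Lip E_*\le CM^j$, the oscillation of $E_*$ on $I$ is bounded. The weights $\omega_t\in[0,1]$ are nonincreasing, so summation by parts gives for $n\ge j$
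\[
E^{(n)}=E^{(j)}-\sum_{j\le t<n}\omega_t(\alpha-a_t)\ge E_*-R\circ\Phi^j .
\]
Therefore $0\le E_*-E\le R\circ\Phi^j$. The mean of $R\circ\Phi^j$ on $I$ is at most $M\int_0^1R\,dx$. This proves $\|E\|_\BMO\le C$.
\end{proof}

\begin{lemma}\label{lem:localize}
Let $v$ be a quasimode such that $\|a_Nv\|\to0$ and $\langle(U^*E_NU-E_N)v,v\rangle\le o(1)$. Then $\|(\one_{\{S\le cT\}})_Nv\|\to1$ for every $c>0$.
\end{lemma}

\begin{proof}
Let $g$ be the Fej\'er mean of $E$ of degree $\lfloor N^{1-\epsilon/2}\rfloor$. Then $\|g\|_\BMO\le\|E\|_\BMO$, and the Lipschitz bound on $E$ gives $\sup|g-E|\le CN^{-\epsilon/2}\log N$. Thus part (1) of Proposition \ref{prop:quasi} holds with $E$ in place of $g$, and $\langle(E\circ\Phi-E)_Nv,v\rangle\le o(1)$. By \eqref{eq:growth} and $|S\circ\Phi-S|\le1$, we get $\langle S_Nv,v\rangle=o(T)$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The uncertainty principle}
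Let $\mathcal C\subset[0,1]$ be the Cantor set of numbers which have an expansion in base $Q$ without the digit $q$. It is Ahlfors--David regular of dimension $\log(Q-1)/\log Q<1$; see \cite[\S5.2]{DJ18a}. Let
\[
\mathcal Gf(\xi)=\sqrt N\int_\R e(-Nx\xi)f(x)\,dx .
\]
The theorem of Bourgain--Dyatlov \cite[Theorem 4, Lemmas 2.1--2.3]{BD}, applied to neighborhoods of $\mathcal C$, gives $\beta_0>0$ such that
\begin{equation}\label{eq:bd}
\|\one_{Y'}\mathcal G\one_Y\|_{L^2(\R)\to L^2(\R)}\le CN^{-\beta_0}
\end{equation}
for any two translates $Y,Y'$ of $\mathcal C+[-\frac2N,\frac2N]$. The norm does not depend on the translations.

We need a version of \eqref{eq:bd} for the set
\[
X=\{x\in[0,1):\ S(x)\le\epsilon T\}
\]
of points which rarely visit the opening. It follows by counting itineraries, as in Anantharaman \cite{An}, Dyatlov--Jin \cite{DJ18b} and Jin \cite{Jin}.

\begin{lemma}\label{lem:fup}
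If $\epsilon$ is small enough, then $\|(\one_X)_N(\one_X)_N^\F\|\le CN^{-\beta_0/2}$.
\end{lemma}

\begin{proof}
1. We first show that for translates $Y,Y'$ of $\mathcal C+[0,1/N]$,
\begin{equation}\label{eq:discretefup}
\|(\one_{Y'})_N\F_N(\one_Y)_N\|\le CN^{-\beta_0}.
\end{equation}
Let $u=(\one_Y)_Nu$, and put
\[
p(\xi)=\sum_ju(j)e(-Nx_j\xi),\qquad f=\sqrt N\sum_ju(j)\one_{[x_j,x_j+1/(4N)]}.
\]
Then $\hat u(m)=N^{-1/2}p(x_m)$ and $\mathcal Gf(\xi)=p(\xi)\int_0^{1/4}e(-t\xi)\,dt$. The last integral has modulus at least $1/(2\pi)$ for $0\le\xi\le2$. Let $Y''$ be the union of the intervals $[x_m,x_m+1/N]$ with $x_m\in Y'$. By \eqref{eq:bd},
\[
\|p\|_{L^2(Y'')}\le CN^{-\beta_0}\|u\|.
\]
The same bound holds for $p'/N$, which has the same form with coefficients $-2\pi ix_ju(j)$. We obtain \eqref{eq:discretefup} by summing the inequalities
\[
\frac1N|p(x_m)|^2\le2\int_{x_m}^{x_m+1/N}\big(|p|^2+N^{-2}|p'|^2\big)\,d\xi .
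\]

\noindent
2. Let $n=T/k$ and $x\in X$. The set $\mathcal E$ of positions $i\le n$ where the base $Q$ digit of $x$ equals $q$ has at most $\epsilon kn$ elements. Replacing these digits and all digits after the $n$-th by $0$, we see that
\[
x\in\mathcal C+q\sum_{i\in\mathcal E}Q^{-i}+[0,Q^{-n}],\qquad Q^{-n}\le QN^{\epsilon-1}.
\]
Hence $X$ is covered by at most
\[
CN^\epsilon\sum_{i\le\epsilon kn}\binom ni\le CN^{\beta_0/4}
\]
translates of $\mathcal C+[0,1/N]$, provided that $\epsilon$ is small. Now sum \eqref{eq:discretefup} over all pairs of translates.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}\label{sec:proof1}
We use a commutator argument with exponential weights, in the manner of Froese--Herbst \cite{FH}. Fix $\epsilon$ as in Lemma \ref{lem:fup} and put $\eta=\alpha\epsilon^2/4$.

\noindent
1. Suppose that no $\beta>0$ has the stated properties. Then, along a sequence of $N\to\infty$, there are unit vectors $u$ and numbers $\lambda_N$ with
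\[
\|(B_N-\lambda_N)u\|\le N^{-\kappa},\qquad\liminf|\lambda_N|\ge1 .
\]
Since $\|B_N\|\le1$, we may assume that $\lambda_N\to\lambda$ with $|\lambda|=1$. Put
\[
\gamma=\big|1-|\lambda_N|\big|^{1/2}+(\log N)^{-1/2},
\]
so that $\gamma\to0$, $\gamma T\to\infty$ and $|\lambda_N|=1+o(\gamma)$. Let
\[
A=-\frac\eta2E_N\quad\text{or}\quad A=E_N^\F,\qquad v=\frac{e^{\gamma A}u}{\|e^{\gamma A}u\|}.
\]
We have $\|A\|\le T$ and $e^{2\gamma T}N^{-\kappa}=N^{-\kappa+o(1)}=o(\gamma)$. By Proposition \ref{prop:weighted} and Lemma \ref{lem:escape},
\begin{equation}\label{eq:conjugated}
B_Nv+\gamma[A,B_N]v=\lambda_Nv+o(\gamma).
\end{equation}

\noindent
2. In particular $B_Nv=\lambda v+o(1)$, so $\|B_Nv\|\to1$. The inequality $(1-t)^2\le1-t^2$ on $[0,1]$ gives
\[
\|(1-\sigma_N)v\|^2+\|(1-\tau_N^\F)U\sigma_Nv\|^2\le1-\|B_Nv\|^2\to0 .
\]
Thus $\sigma_Nv=v+o(1)$, $\tau_N^\F Uv=Uv+o(1)$, and $v$ is a quasimode. Since $I_{\mathbf b}\subset O$, \eqref{eq:hyp} gives $\|(\one_{I_{\mathbf b}})_Nv\|\to0$. As $\mathbf b$ is a palindrome, part (2) of Proposition \ref{prop:quasi} applies to $a$. Hence
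\begin{equation}\label{eq:hole}
\|a_Nv\|\to0,\qquad\|a_N\J v\|=\|a_N^\F v\|\to0 .
\end{equation}

Taking squared norms in \eqref{eq:conjugated} and using $\|B_Nv\|\le1$, we find
\[
\Re\langle[A,B_N]v,B_Nv\rangle\ge-o(1).
\]
Expand $[A,B_N]$ by the Leibniz rule. The three commutators are bounded by Proposition \ref{prop:weighted}, so the inner product equals
\[
\langle[A,\tau_N^\F]Uv,Uv\rangle+\langle[A,U]v,Uv\rangle+\langle[A,\sigma_N]v,v\rangle+o(1).
\]
The first and third terms are purely imaginary, since $A$, $\tau_N^\F$ and $\sigma_N$ are self-adjoint. We conclude that
\begin{equation}\label{eq:virial}
\langle(U^*AU-A)v,v\rangle\ge-o(1).
\end{equation}

\noindent
3. Take $A=-\frac\eta2E_N$. By \eqref{eq:hole} and \eqref{eq:virial}, Lemma \ref{lem:localize} applies to $v$, and $\|(\one_X)_Nv\|\ge1/2$ for large $N$. Since $0\le E\le T$,
\begin{equation}\label{eq:position}
\|(\one_X)_Nu\|\ge\|(\one_X)_Ne^{\gamma A}u\|\ge\tfrac12\|e^{\gamma A}u\|\ge\tfrac12e^{-\eta\gamma T/2}.
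\end{equation}

Next take $A=E_N^\F$. By \eqref{eq:reversal}, the left-hand side of \eqref{eq:virial} equals
\[
-\langle(U^*E_NU-E_N)U^*\J v,U^*\J v\rangle .
\]
The operator $U^*E_NU-E_N=U^*[E_N,U]$ is uniformly bounded, and $U^*\J v=\bar\lambda\J v+o(1)$. Hence Lemma \ref{lem:localize} applies to $\J v$, and $\|(\one_{\{S\le\eta T\}})_N^\F v\|\ge1/2$ for large $N$. Since $E\le S$, this implies $\|e^{\gamma A}u\|\le2e^{\eta\gamma T}$. By \eqref{eq:size}, we have $E\ge2\eta T$ outside $X$. Therefore
\begin{equation}\label{eq:frequency}
\|u-(\one_X)_N^\F u\|\le e^{-2\eta\gamma T}\|e^{\gamma A}u\|\le2e^{-\eta\gamma T}.
\end{equation}

\noindent
4. Combining \eqref{eq:position}, \eqref{eq:frequency} and Lemma \ref{lem:fup} gives
\[
\tfrac12\le CN^{-\beta_0/2}e^{\eta\gamma T/2}+2e^{-\eta\gamma T/2}.
\]
The right-hand side tends to zero, because $\gamma T\to\infty$ and $\gamma T=o(\log N)$. This contradiction proves the gap and the resolvent bound. The bound on $B_N^t$ follows from Cauchy's formula on the circle $|\lambda|=M^{-\beta}$. \qed

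\section{Weyl bounds}

In this section $B_N=U\sigma_N$, where $\sigma$ vanishes outside $W$. We first find a set of small dimension from which all surviving orbits move away. We then show that waves diffracted back towards this set contribute little to a determinant.

\subsection{Covering estimates}
Let $\Gamma_n=\{x:\Phi^t(x)\in W\text{ for }0\le t<n\}$, with $\Gamma_0=\T$. Define
\[
\Lambda=\bigcup_{n\ge0}\Gamma_n\cap\Phi^{-n}(\partial W).
\]
Fix any $\delta'>\delta$. In the second case of Theorem \ref{thm:weyl}, take instead $\delta'=\log|\mathcal A|/\log M$. In both cases $\delta'>0$.

\begin{lemma}\label{lem:cover}
For $0<r\le1$, the set $\Lambda$ can be covered by $Cr^{-\delta'}$ arcs of length $r$. Moreover,
\begin{equation}\label{eq:repel}
d(\Phi(x),\Lambda)\ge M\,d(x,\Lambda),\qquad x\in W .
\end{equation}
\end{lemma}

\begin{proof}
1. Call $[iM^{-n},(i+1)M^{-n}]$ an arc of generation $n$, and let $p_n$ be the number of these arcs which meet $\Gamma_n$. We claim that $p_n\le CM^{\delta'n}$.

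If $\delta'>\delta$, choose $k$ such that at most $M^{\delta'k}$ arcs of generation $k$ meet $\Gamma$. By compactness, there exists $m\ge k$ such that no other arc of generation $k$ meets $\Gamma_m$. Suppose that an arc of generation $n$ meets $\Gamma_n$, and split its digits into blocks of length $k$. Since $\Phi^{ik}(\Gamma_n)\subset\Gamma_m$ for $ik\le n-m$, all but a bounded number of these blocks have at most $M^{\delta'k}$ possible values. This proves the claim.

In the second case, let $x\in\Gamma_n$. If $\Phi^t(x)\notin M^{-1}\Z$ for all $t<n$, then $x$ is interior to an arc of generation $n$ with all digits in $\mathcal A$. Otherwise, let $t<n$ be the first time with $\Phi^t(x)\in M^{-1}\Z$. The first $t$ digits of $x$ are in $\mathcal A$, which leaves at most $M|\mathcal A|^t$ possible points. So $p_n\le C|\mathcal A|^n$. Since $\Gamma$ contains the Cantor set with digits in $\mathcal A$, this also shows that $\delta=\delta'$.

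\noindent
2. The terms with $n\ge j$ in the definition of $\Lambda$ lie in $\Gamma_j$, and the $n$-th term has at most $2|\partial W|p_n$ points. Hence $\Lambda$ is covered by $C\sum_{n\le j}p_n\le CM^{\delta'j}$ arcs of length $M^{-j}$.

\noindent
3. Let $x\in W$ and $y\in\Lambda$. There exists $y'$ with $\Phi(y')=y$ and $d(x,y')=d(\Phi(x),y)/M$. If $y'\in W$, then $y'\in\Lambda$. If not, the short arc from $x$ to $y'$ contains a point of $\partial W\subset\Lambda$. In both cases $d(x,\Lambda)\le d(x,y')$, which gives \eqref{eq:repel}.
\end{proof}

Put
\[
r_i=\frac{(3/2)^i}N,\qquad X_i=\{x:d(x,\Lambda)\le r_i\},\qquad A_i=(\one_{X_i})_N,\qquad L_i=B_N(1-A_i).
\]
Let $\ell$ be the first index with $r_\ell\ge1/2$, so that $A_\ell=1$. For smooth cutoffs, operators such as $A_{i+1}L_i$ have norms which decay rapidly in $i$. For sharp openings we use instead a multipole expansion of the Cauchy kernel, as in Greengard--Rokhlin \cite{GR}.

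\begin{lemma}\label{lem:lowrank}
For $0\le i<\ell$, we can write $A_{i+1}L_i=\sum_{m}\sum_{n\ge0}R_{imn}$, where $m$ takes at most $Cr_i^{-\delta'}$ values, each $R_{imn}$ has rank at most one, and $\|R_{imn}\|\le C2^{-n}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cover}, we can partition $X_{i+1}$ into at most $Cr_i^{-\delta'}$ sets of diameter at most $r_i/10$. Fix one of them, $I$, and a point $x_I\in I$. The nonzero columns of $L_i$ correspond to points $x'\in W\setminus X_i$. For $y=\Phi(x')$ and $x\in I$, \eqref{eq:repel} gives
\[
d(x,y)\ge2r_i-r_{i+1}=r_i/2 .
\]
Thus $|e(x)-e(x_I)|\le r_i$ and $|e(y)-e(x_I)|\ge4d(y,x_I)\ge2r_i$.

By \eqref{eq:kernel}, $(\one_I)_NL_i$ is a sum of $2M$ matrices which, up to bounded diagonal factors, have entries
\[
\frac1{N(e(y)-e(x))}=\frac1N\sum_{n\ge0}\frac{(e(x)-e(x_I))^n}{(e(y)-e(x_I))^{n+1}}.
\]
In each of them the points $x$ and the points $y$ are $1/N$-separated. The $n$-th term has rank at most one. Since $r_i\ge1/N$, its norm is at most
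\[
\frac{2^{-n}}N(2Nr_i)^{1/2}\Big(\sum_yd(y,x_I)^{-2}\Big)^{1/2}\le\frac{2^{-n}}N(2Nr_i)^{1/2}\Big(\frac{CN}{r_i}\Big)^{1/2}\le C2^{-n}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}\label{sec:proof2}
We use the approximate inverse construction of Li \cite[\S3]{Li}, in which the separation between successive cutoffs varies geometrically, and count the zeros of a determinant as in \cite{DJ17,Li}. For $\zeta\in\C$,
\[
1-A_i=(1-\zeta B_N)(1-A_i)+\zeta A_{i+1}L_i+\zeta(1-A_{i+1})L_i .
\]
Iterate this from $i=0$ until the factor $1-A_\ell=0$ appears, and add the identity $A_0=(1-\zeta B_N)A_0+\zeta B_NA_0$. We obtain a matrix polynomial $Z(\zeta)$ such that
\[
(1-\zeta B_N)Z(\zeta)=1-\zeta B_NA_0-\sum_{i=0}^{\ell-1}\zeta^{i+1}A_{i+1}L_iL_{i-1}\cdots L_0 .
\]
Let $F(\zeta)$ be the determinant of the right-hand side. It is a polynomial divisible by $\det(1-\zeta B_N)$, and $F(0)=1$.

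For operators $R_j=\langle\,\cdot\,,g_j\rangle f_j$ with summable norms, we have
\begin{equation}\label{eq:det}
\Big|\det\Big(1+\sum_jR_j\Big)\Big|\le\prod_j(1+\|R_j\|).
\end{equation}
Indeed, for a finite family the determinant is the sum of all principal minors of the matrix $(\langle f_j,g_{j'}\rangle)$. Each minor is the inner product of two wedge products, so it is bounded by the product of the corresponding numbers $\|f_j\|\|g_j\|$. The general case follows by taking limits.

By Lemma \ref{lem:cover}, $B_NA_0$ is a sum of at most $CN^{\delta'}$ contractions of rank one. The operators $L_i$ are contractions as well. Lemma \ref{lem:lowrank} and \eqref{eq:det} therefore give, for $|\zeta|=2M^\nu$ and with constants depending on $\nu$,
\begin{align*}
\log|F(\zeta)|&\le CN^{\delta'}+C\sum_{i=0}^{\ell-1}r_i^{-\delta'}\sum_{n\ge0}\log\big(1+C|\zeta|^{i+1}2^{-n}\big)\\
&\le CN^{\delta'}\sum_{i\ge0}(i+1)^2(2/3)^{i\delta'}\le CN^{\delta'}.
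\end{align*}
By Jensen's formula, $F$ has at most $CN^{\delta'}$ zeros in $\{|\zeta|\le M^\nu\}$. These include the reciprocals of all eigenvalues of $B_N$ of modulus at least $M^{-\nu}$, with multiplicity. Hence $\mathcal N_N(\nu)\le CN^{\delta'}$, which proves both statements. \qed

\end{document}
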